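\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\fp}{\mathsf p}
\newcommand{\fq}{\mathsf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\br}{\mathbf r}
\newcommand{\bv}{\mathbf v}
\newcommand{\ri}{\mathrm i}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{A Bose Formula for Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A closed surface in $\RP^3$ is hyperbolic if its second fundamental form is everywhere indefinite. We describe the space of lines which miss such a surface. Each of its components is contractible. For a generic surface, the number of components on either side is $1+z/2$, where $z$ counts the alternating quadritangent lines on that side. This number can be arbitrarily large. Since it is never zero, each side contains a line, as Arnold conjectured.
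\end{abstract}
\maketitle

\section*{Introduction}
By a {\em hyperbolic surface} we mean a closed connected surface $M$, smoothly embedded in $\RP^3$, whose second fundamental form has signature $(1,1)$ at every point. Such a surface is a torus, and is the common boundary of two compact domains $X$ and $Y$. For the ruled quadric, the lines in the interior of either domain form an open ball. Arnold \cite{Ar} conjectured that for any hyperbolic surface both domains contain lines in their interiors. Khovanskii and Novikov \cite{KN1} proved that $X$ contains a line when there is a line disjoint from $X$ and all planes through it cut $X$ in convex sets. In that case the lines in $X$ form a convex set. In \cite{KN2} they treated surfaces in $\R^3$ asymptotic to a quadratic cone, and showed that lines need not exist under slightly different asymptotic conditions.

In this paper we determine the homotopy type of the space of lines on each side, with no convexity assumption. Its components are always contractible (Theorem \ref{contractible}), but there may be arbitrarily many of them (Proposition \ref{many}). Our main result counts them in terms of tangencies.

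Suppose that a line in $X$ touches $M$ at four points $x_1,\dots,x_4$, listed in cyclic order. Lift the points to $S^3$, and let $\nu_j$ be the unit normals pointing out of $X$. We call the line {\em alternating} if $\det(x_j,x_k,\nu_j,\nu_k)$ has one sign for the four pairs of adjacent points and the other sign for the two pairs of opposite points. We call $M$ {\em generic} if
\begin{enumerate}
\item no line has contact of infinite order with $M$ or with its dual;
\item no line is tangent to $M$ at five points;
\item if a line is tangent at four points, then the contacts are ordinary, and the cross-ratio of the points differs from that of the tangent planes.
\end{enumerate}
Generic surfaces are dense, by multijet transversality. For such a surface, we show in Theorem \ref{main} that the number $c$ of isotopy classes of lines in the interior of $X$, isotopies being through lines, is related to the number $z$ of alternating lines in $X$ by
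\begin{equation}\label{bose}
c=1+\frac z2 .
\end{equation}
This resembles Bose's formula \cite{Bo} for a generic oval, by which the inscribed osculating circles outnumber the inscribed tritangent circles by two. Arnold's conjecture follows from the inequality $c\ge1$.

Plane sections of $M$ are described in \S1, and contractibility is proved in \S2. The rest of the paper compares two circles attached to a line: the circle of its points, which is cut by $M$, and the circle of planes through it, which is cut by the dual surface. In \S3 and \S4 we extract from these a configuration on the product of the two circles. In \S5 the configurations yield a section of a vector bundle over the space of lines, whose index around the lines in $X$ is determined by an Euler class. A local computation of the same index in \S6 gives \eqref{bose}. The encoding of contacts by signed permutations occurs in \cite{KN1}, and the configuration excluded in \S4 is the one in Kontsevich's observation on four graphs through a point \cite{Gh}.

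\section{Plane Sections of Hyperbolic Surfaces}
We represent both points and planes by unit vectors in $\R^4$. The planes through a point $x$ or a line $\ell$ form a plane $x^*$ or a line $\ell^*$ in the dual space. The tangent planes of $M$ form an immersed hyperbolic surface $M^*$, whose dual is $M$.

The asymptotic directions show that $\chi(M)=0$. Since $\RP^3$ is parallelizable, $\chi(M)\equiv[M]^3$ modulo $2$. Thus $M$ is null-homologous modulo $2$, and so it is a separating torus.

\begin{prop}\label{sections}
The surface $M^*$ is embedded. A plane transverse to $M$ meets it in a single circle, and a tangent plane meets it in two circles which cross once.
\end{prop}
\begin{proof}
For $x\in\RP^3$ let $C_x=\{p\in M: x\in T_pM\}$. This is the zero set of $\langle x,\nu\rangle$. Because $d\nu$ is invertible, it is a smooth curve if $x\notin M$. If $x\in M$, its only singularity is a node at $p=x$, which is resolved in the two possible ways when $x$ moves into $X$ or $Y$. The family $C_x$ is locally trivial over $M$ and over the interior of each domain.

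The contractible components of the $C_x$ form a finite covering of the interior of $X$. Choosing continuously a point in the disc bounded by each component maps this covering to $M$. Over a parallel copy of $M$ the map has total degree zero, because that copy bounds. The same is true in $Y$.

Suppose that the node belongs to a figure eight. Its resolutions consist of two circles and of one circle, the class of the latter modulo $2$ being the sum of the other two. Disjoint essential circles on a torus are parallel, so the numbers of contractible circles in the two resolutions differ by one. Each such circle passes close to $x$, and so contributes $1$ to the degree. The other components contribute equally on both sides, which is a contradiction.

Hence the node is the only crossing of two circles $C_x^+$ and $C_x^-$. These can be labelled consistently, using the orientation and coorientation of $M$. Their resolutions are essential, and all other components are contractible. The contractible components therefore form a proper open and closed subset of the connected manifold $\{(x,p):p\in C_x\}$, so there are none.

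It follows that $T_pM\cap M$ is the union of the closed sets $\gamma_p^\pm=\{x\in M:p\in C_x^\pm\}$. These meet only at $p$, where each contains one branch of the node. They are cycles modulo $2$ which cross once, so both are essential in the plane. Suppose that $q\neq p$ has the same tangent plane, and say $q\notin\gamma_p^-$. Then $\gamma_p^-$ is the disjoint union of the cycles $\gamma_p^-\cap\gamma_q^\pm$. Each misses an essential cycle $\gamma_q^\mp$, and so is null-homologous, a contradiction. Thus $M^*$ is embedded. Applying the description of the curves $C_x$ to $M^*$ gives the remaining assertions.
\end{proof}

A transverse section bounds a disc on one side and a M\"obius band on the other. A tangent section bounds two {\em bigons}, one in $X$ and one in $Y$. Each bigon occupies two opposite {\em sectors} at the point of tangency $p$, and its {\em core}, which runs from $p$ back to $p$, is a one-sided loop. Displacing the plane turns one bigon into a disc and the other into a M\"obius band.

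We give each point off $M$ the {\em color} of the domain containing it. We give a plane off $M^*$ the color $X$ or $Y$ according to the domain which it meets in a disc. The color changes across $M^*$. A line $\ell$ is transverse to $M$ exactly when $\ell^*$ is transverse to $M^*$, and then
\begin{equation}\label{count}
\#(\ell\cap M)=\#(\ell^*\cap M^*).
\end{equation}
This formula of Arnold (see \cite{KN2}) holds because the pencil $\ell^*$ defines a circle-valued Morse function, with only saddles, on the blow-up of $M$ at $\ell\cap M$.

The discs $X\cap\xi$, for $\xi$ of color $X$, are isotopic. Their dual class is odd on the core of a bigon, so they can all be cooriented to represent one class $u_X\in H^1(X;\Z)$. Define $u_Y$ similarly. We will use three locally constant functions.
\begin{itemize}
\item Let $x\perp\xi$ be unit vectors representing a point and a plane of the same color. Put $\sigma(x,\xi)=1$ if $\xi\in T_xS^3$ points to the positive side of the disc, and $\sigma(x,\xi)=-1$ otherwise. This is odd in each argument.
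\item Let $x,x'$ be points and $\xi,\xi'$ planes through both, all of color $X$. The {\em bracket} $[x,x';\xi,\xi']$ is the value of $u_X$ on a loop going from $x$ to $x'$ in $X\cap\xi$ and returning in $X\cap\xi'$. It is skew and additive in each pair of arguments.
\item For a sector $S$ of a bigon, $\tau(S)$ is the sign of $u_X$ or $u_Y$ on the core, oriented to arrive at $p$ through $S$.
\end{itemize}
If $\xi$ is near a tangent plane, then $\sigma(\cdot,\xi)$ has opposite values in the two sectors of its color, since the core lifts to a path from $p$ to $-p$. As $M$ is connected, there is thus a constant $\kappa=\pm1$ with
\begin{equation}\label{kappa}
\tau(S)\,\sigma(x,\xi)=\kappa
\end{equation}
whenever $x$ lies in a sector $S$ of $X$ and the vector $\xi$ is near the outward normal.

\section{Components of the Space of Lines}
Let $\LL_X$ be the compact set of lines in $X$, and $\LL_X^\circ$ the open set of lines in its interior. Regarding $\ell$ and $\ell^*$ as orthogonal planes in $\R^4$, we identify the cotangent space at $\ell$ to the space of lines with $\ell\otimes\ell^*$. A point $x$ where $\ell\in\LL_X$ touches $M$ has the {\em contact covector} $x\otimes\nu(x)$. By Proposition \ref{sections}, distinct contacts have distinct tangent planes.

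If some direction is negative on all contact covectors, then near $\ell$ the set $\LL_X$ is the region below a Lipschitz graph, and $\LL_X^\circ$ is its interior.

The next theorem should be compared with the result of Cheong, Goaoc and Holmsen \cite{CGH} that components of transversals to disjoint open convex sets in $\R^3$ are acyclic.

\begin{theorem}\label{contractible}
For every hyperbolic surface, each component $K$ of $\LL^\circ_X$ is contractible.
\end{theorem}
\begin{proof}
Let $H$ be the union of the lines in $K$, an open set, and let $x\in H$. The dual of a line in $X$ contains no plane of color $X$. Hence the disc bounded by $M^*$ in $x^*$ has color $X$. By \eqref{count}, the lines of $\LL_X^\circ$ through $x$ correspond to the linear forms which are positive on a lift of this disc. They form an open convex set, whose closure contains every line of $\LL_X$ through $x$.

This has two consequences. First, if $x\in\ell\in\LL_X$ and $x\in H$, then
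\begin{equation}\label{nonull}
\text{no positive combination of contact covectors has the form }x\otimes\xi,
\end{equation}
even with $\xi=0$. Indeed, the contact covectors are nonpositive on an open set of infinitesimal rotations of $\ell$ about $x$, and none vanishes identically on these rotations.

Second, intersect the lines of $K$ with a fixed plane of color $X$. This is a submersion with convex fibers onto a domain $K'$ in a disc, so it is a homotopy equivalence. It remains to show that $K'$ is simply connected.

Otherwise, some loop in $K$ maps to a curve with odd winding number about a point $x_0\notin K'$ of the disc. The lines of this loop sweep out a cycle modulo $2$ in $H$. It is null-homologous, since it misses a one-sided loop in $Y$, and it separates $x_0$ from $Y$. Let $F$ be the set of points outside $H$ which it separates from $Y$ modulo $2$. Then $F$ is compact and nonempty, and it is open in the complement of $H$. So it contains a point $x$ of $\partial H$, which lies on a line $\ell\in\partial K$.

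If a rotation about $x$ were negative on all contact covectors of $\ell$, it would move $\ell$ into $K$, and $x$ would lie in $H$. By Carath\'eodory's theorem, some convex combination of at most three contact covectors therefore has the form $x\otimes\xi$. As the points and the tangent planes are distinct, exactly three occur, and they are linearly independent.

The tensors of rank one form a conic in the plane of this triangle. The conic contains the vertices and no other point of the sides. Hence an arc of it runs within the triangle from $x\otimes\xi$ to a vertex. By \eqref{nonull}, the first factors along this arc form a path outside $H$ from $x$ to $M$. This contradicts $x\in F$.
\end{proof}

\begin{prop}\label{many}
For every $m$ there is an open set of hyperbolic surfaces for which $\LL_X^\circ$ has at least $m$ components.
\end{prop}
\begin{proof}
The fibers of the Hopf map $\RP^3\to S^2$, $\pm(\zeta,\omega)\mapsto[\zeta:\omega]$, are lines, and all other lines map onto circles. The preimage of a smooth curve is flat \cite{Pi}, hence hyperbolic.

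Let $\Omega_0$ consist of $m$ disjoint round discs, joined in an open chain by arcs of the equator. Let $\Omega_\epsilon$ be smooth discs shrinking to $\Omega_0$, bounded near the midpoints of the arcs by the parallels of latitude $\pm\epsilon$. Let $X_\epsilon$ be their preimages. Let $\Phi$ be a diffeomorphism, supported near the fibers over the midpoints, which shifts latitude by $\delta\cos(4\arg\zeta)$ close to those fibers. For a fixed small $\delta$, the boundary of $\Phi(X_\epsilon)$ is hyperbolic for all small $\epsilon>0$.

No circle through a midpoint lies in $\Omega_0$. So, if $\delta$ is small, a line in $\Phi(X_0)$ meeting the image of a midpoint fiber would be close to that fiber. It would then cross the quadric $|\zeta|=|\omega|$ four times, which is impossible. By compactness, for small $\epsilon$ no line in $\Phi(X_\epsilon)$ meets the annuli across the middles of the necks. These annuli separate the fibers over the centers of the $m$ discs. All of this persists under small perturbations.
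\end{proof}

\section{Samples and Their Reduction}
From now on $M$ is generic. We will also use $C^2$-small perturbations of $M$, to which \S1 applies. Orient each line $\ell$, and orient $\ell^*$ so that together they give the orientation of $\R^4$.

\subsection{Removable Pairs}
A {\em sample} on $\ell$ is a finite family $W$ of points of $\ell\setminus M$ and planes of $\ell^*\setminus M^*$, with both colors present on both circles. Repetitions are allowed. A {\em run} is a maximal string of consecutive members of one color. The runs on $\ell$ are called {\em chords} if their color is $X$, and {\em gaps} if it is $Y$. When comparing $\sigma$ at the two ends of an arc, we use the endpoints of a lift of the arc to $S^3$.

The sample is {\em coherent of rank $k$} if each circle has $2k$ runs, and neither $\sigma$ nor the bracket changes when an argument moves along a run. If $\ell$ is transverse to $M$, a sample meeting every component of $\ell\setminus M$ and $\ell^*\setminus M^*$ is called {\em full}. Full samples are coherent, by \eqref{count} and continuity.

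Let $W$ be coherent of rank at least two. Let $P$ consist of a run $I$ on $\ell$ and a run $J$ of the opposite color on $\ell^*$. Take $a\in I$ and $b\in J$, and let $a_\mp,b_\mp$ be the members just before and after these runs. We call $P$ {\em removable} if $W\setminus P$ is coherent,
\begin{equation}\label{flip}
\sigma(a_-,b)=-\sigma(a_+,b),\qquad \sigma(a,b_-)=-\sigma(a,b_+),
\end{equation}
and the following {\em sign} is nonzero:
$$h(P)=\begin{cases}\sgn[a_-,a_+;b,b_0]&\text{if $I$ is a gap},\\
\sgn[a_0,a;b_-,b_+]&\text{if $I$ is a chord}.\end{cases}$$
Here $a_0,b_0$ are members of color $X$ outside $P$; the choice is immaterial by coherence. We also call $I$ a removable gap or chord.

Write $V\to V'$ if $V'$ is obtained from $V$ by a sequence, possibly empty, of removals. A subfamily is {\em dense} in a sample if it meets every run. Removals in the two then correspond bijectively, and preserve density. A {\em minor} of $V$ is a dense subfamily of some $V'$ with $V\to V'$. A minor of a minor is again a minor.

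\begin{lemma}\label{exchange}
Let $V\to V'$, and let $P$ be removable in $V$. Then either
\begin{enumerate}
\item[(i)] $V'\setminus P$ is dense both in $V'$ and in some $V''$ with $V\setminus P\to V''$; or
\item[(ii)] $P$ consists of two runs of $V'$. If $V'$ has rank at least two, then $P$ is removable in $V'$ with the same sign, and $V\setminus P\to V'\setminus P$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{flip} and coherence, either run of a removable pair determines the other. So distinct removable pairs $P=(I,J)$ and $P'=(I',J')$ are disjoint.

Suppose that $I$ is a gap and $I'$ a chord. Multiply the four values of $\sigma$ given by the two neighbors of $I$ and the two neighbors of $J'$. Removability of $P'$ shows that the product is $-1$ exactly when $I$ and $I'$ are adjacent. Removability of $P$ shows that it is $-1$ exactly when $J$ and $J'$ are adjacent. Thus two pairs are adjacent on both circles or on neither.

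If they are adjacent, $V\setminus(P\cup P')$ is dense in both $V\setminus P$ and $V\setminus P'$. If they are not, and the rank is at least three, each remains removable, with the same sign, after the other is removed.

Now follow the sequence $V\to V'$. The removal of $P$ commutes with each step until $P$ is itself removed, an adjacent pair is removed, or the sequence ends. The first two cases give (i), the later steps being transferred by density. The last case gives (ii).
\end{proof}

In particular, a minor of $V$ which is disjoint from $P$ is a minor of $V\setminus P$. It follows that if $W\subset W'$ are minors of $V$, then $W$ is a minor of $W'$.

\begin{lemma}\label{wall}
Suppose that $(M,\ell)$ passes with nonzero speed through a single ordinary tangency, and that $\ell$ crosses $M$ elsewhere. Then a full sample gains or loses a removable pair $P$. This is a gap or a chord according as $\ell$ points into a sector $S$ of $X$ or of $Y$. With a suitable choice of the sign of $u_Y$, we always have $h(P)=\tau(S)$.
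\end{lemma}
\begin{proof}
Suppose that $S$ belongs to $X$. To leading order, $Y$ is $\{w\ge t^2-y^2\}$ and $\ell$ is $\{y=0,\ w=\epsilon\}$. For $\epsilon>0$ there is a new gap $|t|<\sqrt\epsilon$. The plane $w=\epsilon+my$ meets $Y$ in
$$t^2-(y+m/2)^2\le\epsilon-m^2/4 .$$
So the planes with $|m|<2\sqrt\epsilon$ form a new run of color $X$.

In these planes $a_-$ and $a_+$ lie in opposite sectors of $X$. In the planes $b_-$ and $b_+$, the point $a$ lies in opposite sectors of $Y$. This gives \eqref{flip}. The rest of the sample is full for $\epsilon<0$, and hence coherent. The loop defining $h(P)$ is a core arriving through $S$.

The same argument applies with the colors exchanged. The loop defining $h(P)$ is then the core of the bigon in $X$, directed by the orientation of $\ell$. Thus $h(P)\tau(S)$ is constant on $M$, and we choose the sign of $u_Y$ to make it $1$.
\end{proof}

Call a sample {\em faithful} if it is a minor of a full sample after a small perturbation of $M$ making it transverse to $\ell$. Any two such perturbations are joined by a path having only the events in Lemma \ref{wall}, away from the sample. So by Lemma \ref{exchange} the choice is immaterial, and faithfulness is an open condition.

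If $\ell\notin\LL_X\cup\LL_Y$, every finite subset of $(\ell\setminus M)\cup(\ell^*\setminus M^*)$ lies in a faithful sample. To see this, enlarge it to meet every component. Perturb $M$ so that contacts of even order disappear and contacts of odd order become single crossings. Then \eqref{count} shows that $\ell^*$ had at most as many changes of color as $\ell$. By duality the numbers are equal, so the enlarged sample has become full.

\begin{lemma}\label{pencil}
Let $W$ be faithful of rank at least two. Let $x\in W$ be a point of color $X$ and $\eta\in W$ a plane of color $Y$. Measure angles on $\ell$ and $\ell^*$ from $x$ and $\eta$, and use unit vectors with angles in $(0,\pi]$. For each $\epsilon=\pm1$ there is a removable pair $P$, containing neither $x$ nor $\eta$, which is either a chord or a gap with $h(P)\sigma(a_+,b)=\epsilon$.
\end{lemma}
\begin{proof}
Call such pairs {\em good}. Let $\ell_s$ be the result of turning $\ell$ through the angle $s\ge0$ about $x$ in the plane $\eta$, and let $V_s$ be a full sample on it containing $x$ and $\eta$. After perturbing $M$, only the events of Lemma \ref{wall} occur. The point with angle $t$ moves across the plane with angle $\theta$ at the speed $\pm\sin t\sin\theta$, the sign being set by the sense of rotation. By \eqref{kappa}, we can choose this sense so that every disappearing pair is good.

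On the disc $Y\cap\eta$, the angle of the line joining a point to $x$ has a bounded continuous lift $\varphi$. Label each gap of $V_s$ by $\varphi-s\in\pi\Z$. Labels are constant in time, and gaps which merge or split have equal labels. Lemma \ref{exchange} holds, with the same proof, if only removals respecting labels are allowed.

We maintain sequences $V_0\to W_0$ and $V_s\to W_s$, the first consisting of good removals, with $W_0$ isomorphic to $W_s$. Here an isomorphism is a bijection of runs respecting order, colors, $\sigma$, brackets, labels, $x$ and $\eta$. Initially both sequences are empty. When a pair appears, we prefix its removal to the second sequence. When a pair $P$ disappears, we apply Lemma \ref{exchange} to $V_s\to W_s$. In case (i) we replace $W_s$ by $V''$. In case (ii) we remove $P$ from $W_s$ and the corresponding good pair from $W_0$.

This can be continued while $W_0$ has rank at least two. For large $s$, however, $V_0$ and $V_s$ have no label in common. Hence $V_0$ can be reduced to rank one by good removals.

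Finally, $W$ is dense in some $V'$ with $V_0\to V'$. Apply Lemma \ref{exchange} to this sequence and to the good removals in turn. Since $W$ has rank at least two, case (ii) must eventually occur. Its first occurrence gives a good pair in $W$.
\end{proof}

\subsection{Pure Samples}
A coherent sample is {\em gap-pure} if it has rank one or all its gaps are removable. Define {\em chord-pure} likewise, and call a sample {\em pure} if it is either.

The proof of Lemma \ref{exchange} shows that minors of a gap-pure sample are gap-pure, since removing a chord is equivalent to removing an adjacent gap. In rank at least two all its gaps have the same sign $h_X$. Indeed, any two gaps can be compared in a minor of rank two, where $[x_1,x_2;\xi_1,\xi_2]=[x_2,x_1;\xi_2,\xi_1]$. This sign passes to minors of rank at least two. In the same way, chord-pure samples have chord-pure minors and a sign $h_Y$.

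\begin{prop}\label{pure}
The pure minors of a faithful sample $W$, ordered by inclusion, form a contractible poset.
\end{prop}
\begin{proof}
We use induction on the size of $W$. If $W$ is pure, the poset has a largest element. Otherwise, every pure minor is disjoint from some removable pair, and such pairs exist by Lemma \ref{pencil}. By the nerve theorem, it suffices to show that the pure minors disjoint from any nonempty set $\mathcal P$ of removable pairs form a contractible poset. By induction, it is enough that deleting $\mathcal P$ from $W$ leaves a minor.

Some gap and some chord do not occur in $\mathcal P$. Choose $P\in\mathcal P$ such that the preceding run on $\ell$ does not occur in $\mathcal P$. Delete $P$, together with the adjacent member of $\mathcal P$ if there is one. By the proof of Lemma \ref{exchange}, the result is a minor in which the other members of $\mathcal P$ are removable. (In rank two there are no other members.) Now repeat.
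\end{proof}

For an oriented line $\ell_0$ in $X$ or $Y$, let $o(\ell_0)=-\sgn u_X(\ell_0)$ or $-\sgn u_Y(\ell_0)$ respectively. This is nonzero and locally constant.

\begin{lemma}\label{near}
On lines near $\ell_0\in\LL_X$, every faithful sample is gap-pure, and $h_X=o(\ell_0)$ in rank at least two. Near $\ell_0\in\LL_Y$, every faithful sample is chord-pure, with $h_Y=o(\ell_0)$.
\end{lemma}
\begin{proof}
It suffices to treat a full sample near $\ell_0\in\LL_X$. Near each contact of $\ell_0$, write $X$ as $\{w\le g(t,y)\}$, with the line as the $t$-axis. If the contact is ordinary, $g(t,0)$ is convex and there is at most one gap, which is closed by adding a small bump to $g$.

Otherwise, $g(t,0)$ is $C^2$-small on a short interval, outside which it is positive. It can be replaced by any other such function through a $C^2$-small change of $M$. So again we can close any one gap through a single ordinary tangency, keeping the others.

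By Lemma \ref{wall} the gap is removable with sign $\tau(S)$, where $S$ is close to the sector into whose closure $\ell_0$ points. As $\ell_0$ is a core of the bigon leaving through that sector, $\tau(S)=o(\ell_0)$.
\end{proof}

\section{Patterns on the Torus of Flags}
The products $x\otimes\xi$ of unit vectors in $\ell$ and $\ell^*$ form a torus $T$. It has angular coordinates $(t,\theta)$, defined modulo $(\pi,\pi)$ and $(2\pi,0)$. There is a splitting $\ell\otimes\ell^*=E_+\oplus E_-$ into complex lines, in which this point has components $(e^{\ri(\theta-t)},e^{\ri(\theta+t)})$.

Two points of $T$ are {\em positive} or {\em negative} to each other according to the sign of
$$\sin(t'-t)\sin(\theta'-\theta)=\det(x,x',\xi,\xi').$$
The points positive to $\fq$ form the {\em square} $\fq+(0,\pi)^2$ with {\em corner} $\fq$. It is the intersection of $T$ with an open half-space.

A {\em box} is an open coordinate rectangle with sides at most $\pi$. Consider a finite nonempty family of boxes whose projections to $\R/\pi\Z$ are disjoint in each coordinate. The positive pairs of boxes form a graph $\Gamma^+$, and the negative pairs form its complement $\Gamma^-$. The family is {\em small} if it lies in a square. For this it is enough that one point from each box does, since the corner can be moved out of the projections of the boxes.

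\begin{lemma}\label{small}
The family is small if $\Gamma^+$ is a path on four vertices, or if either graph has an isolated vertex or at least three components.
\end{lemma}
\begin{proof}
Replace the boxes by points. For a path $\fp_1\fp_2\fp_3\fp_4$, put $\fp_2$ at the origin, so that $\fp_1,\fp_3,-\fp_4$ lie in $(0,\pi)^2$. We may assume that $\fp_1$ is northwest of $\fp_3$. Then $-\fp_4$ is northwest of $\fp_3$, and either southwest or northeast of $\fp_1$. In the first case, put the corner just to the right of $-\fp_4$ and just above the bottom edge. In the second, put it just below $-\fp_4$ and just inside the right edge.

Reversing $\theta$ exchanges the graphs, so it remains to consider $\Gamma^-$. If $\fp$ is isolated, put the corner just southwest of it. If there are at least three components, take $\fp$ in a component $C$. In the square with corner $\fp$, the points outside $C$ split into a southwest group and a northeast group. Choose a point from each, and a corner $\fq$ between the groups.

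The points positive to both chosen points fill two mutually positive rectangles, one containing $\fq$ and the other $\fp$. Being connected in $\Gamma^-$, the component $C$ lies in the second. So every point is positive to $\fq$.
\end{proof}

A {\em pattern} is a family for which $\Gamma^+$ has no induced path on four vertices. By Seinsche's theorem \cite{Se}, for a pattern with at least two boxes exactly one of $\Gamma^\pm$ is connected. We say that a small pattern has {\em type $\pm$} if $\Gamma^\pm$ is connected, so that a single box has both types. Any other pattern has type $\pm$ if $\Gamma^\pm$ is disconnected. In all cases, a pattern of type $\pm$ with at least two boxes contains a pair of sign $\pm$.

\begin{lemma}\label{branch}
A pattern of type $\pm$ carries a preferred continuous real branch of $\theta\mp t$ modulo $\pi$, unique up to a constant in $\pi\Z$. For a small pattern it can be taken to be a branch modulo $2\pi$. If the union of one pattern of type $\pm$ is contained in that of another, their preferred branches agree.
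\end{lemma}
\begin{proof}
Consider type $+$. On a small pattern use the coordinates of a square containing it. The values of $\theta-t$ at a positive pair then differ by less than $\pi$. Since $\Gamma^+$ is connected, this determines the branch.

Suppose that $N$ is not small. By Lemma \ref{small}, $\Gamma^+$ has two components $C_1,C_2$, each with at least two boxes. Each is small, being negative to a point of the other. In the pattern $N'=C_1\cup(-C_2)$ all pairs between the two parts are positive. By Seinsche's theorem its negative graph has at least four components. So $N'$ is small and of type $+$, and we transfer its branch to $N$.

Let $N_0\subset N$ both have type $+$. If $N$ is small, one square serves for both. If only $N_0$ is small, it lies in $C_1$ or in $C_2$. If neither is small, the two components of $N_0$ lie in different $C_j$, and we may take $N_0'\subset N'$. In each case the branches agree.
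\end{proof}

Let $W$ be gap-pure, and let $b\in W$ be a plane of color $X$. Then $\sigma(\cdot,b)$ changes sign across exactly one gap. The {\em box of $b$} is the product of the arcs $(a_-,a_+)$ and $(b_-,b_+)$, lifted so that $\sigma(a_+,b)=1$. There is one box for each gap. Passing to a minor containing $b$ can only enlarge the box of $b$.

\begin{prop}\label{pattern}
The boxes of a faithful gap-pure sample form a pattern. If the sample is also chord-pure, every pair of its boxes has sign $h_Xh_Y$.
\end{prop}
\begin{proof}
Suppose that four boxes induce a path, and remove all other gaps. No chord of this minor is removable. For otherwise two of the boxes would lie in a single box of a smaller minor, and would have the same neighbors among the other two; this does not happen in a path on four vertices.

By Lemma \ref{small} the four boxes lie in a square. Its corner may be taken at members $x,\eta$ of the sample, of colors $X,Y$. With the conventions of Lemma \ref{pencil}, every gap has $h(P)\sigma(a_+,b)=h_X$. This contradicts that lemma for $\epsilon=-h_X$.

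For the second assertion we may assume that the rank is two. Take $x_1,x_2$ and $\xi_1,\xi_2$ of color $X$ from different runs, in increasing order within half-circles, with $\sigma(x_1,\xi_1)=-1$ and $\sigma(x_2,\xi_1)=1$. Then $h_X=\sgn[x_1,x_2;\xi_1,\xi_2]$. The boxes are positive exactly when $\sigma(x_1,\xi_2)=\sigma(x_2,\xi_2)=-1$. In that case the run between $\xi_1$ and $\xi_2$ is paired with $x_2$, and $h_Y=h_X$. Otherwise it is paired with $x_1$, and $h_Y=-h_X$.
\end{proof}

\section{The Euler Class}
Let $\G=S^2\times S^2$ be the space of oriented lines, and let $U\subset\G$ consist of those contained in neither domain. The bundle $E_+\oplus E_-$ is isomorphic to $T\G$. With the resulting orientation, $e(E_+)e(E_-)=\chi(\G)=4$.

To compare samples on different lines, we specify a sample by a finite set of points and planes of $\RP^3$, which are projected orthogonally to $\ell$ and $\ell^*$. Let $\K(\ell)$ be the order complex of pairs $W\subset W'$ of such sets which give pure faithful samples on $\ell$, ordered by shrinking $W$ and enlarging $W'$. These are subcomplexes of a single complex, and each simplex belongs to $\K(\ell)$ for an open set of lines.

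The poset of intervals of a poset is homeomorphic to the poset itself \cite{Wa}. Any finite number of samples lie in a faithful one. So Proposition \ref{pure} shows that $\K(\ell)$ is contractible for $\ell\in U$.

A {\em selection} is a continuous map $f$ with $f(\ell)\in\K(\ell)$. Given one, subtract half the largest barycentric coordinate from every coordinate, discard the negative results, and renormalize. After this {\em truncation}, each $\ell$ has a neighborhood mapped into one simplex of $\K(\ell)$.

Selections exist and extend from closed subpolyhedra, by the usual induction over skeleta (compare \cite{Us}). Namely, choose successively locally finite open covers $\mathcal U_0,\mathcal U_1,\dots$, and for each member $O$ a finite complex $K_O$ contained in all $\K(\ell)$ with $\ell\in O$. We may arrange that $K_O$ contains the given truncated values over $O$, and that the union of the earlier $K_{O'}$ with $O'\cap O\ne\emptyset$ contracts in $K_O$. In a fine triangulation, map each $j$-simplex into $K_O$ for some $O\in\mathcal U_j$ containing it. Applying this to $U\times[0,1]$ shows that any two selections are homotopic through selections.

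Consider a vertex $(W,W')$ with $W'$ gap-pure. Its {\em pattern} consists of the boxes, taken in $W'$, of the planes of color $X$ in $W$. For each of these planes mark a point in its box, depending continuously on $\ell$. The patterns of the vertices of a simplex are nested.

Fix a selection $f$. Let $w_\pm(\ell)$ be the total weight in $f(\ell)$ of the vertices having a pattern of type $\pm$. When it is nonzero, average the preferred branch of $\theta\mp t$ over the marked points of each such vertex, and let $m_\pm$ be the weighted mean of the results. By Lemma \ref{branch},
\begin{equation}\label{defs}
s_\pm=w_\pm^2\,e^{2\ri m_\pm}
\end{equation}
are well-defined continuous sections of $E_\pm^{\otimes2}$ over $U$.

The function $o$ divides the oriented lines in $X$ into two copies of $\LL_X$.

\begin{prop}\label{index}
The section $s=(s_+,s_-)$ has no zeros in $U$ near either copy of $\LL_X$, and its index around each copy is $4$.
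\end{prop}
\begin{proof}
The first assertion follows from Lemma \ref{near}. The index does not depend on the selection or on the marked points. So we may mark the centers of the boxes, and construct $f$ on unoriented lines.

Let $Z_\pm$ be the closed subset of $\G$ where $s_\pm$ is zero or undefined. At a point of $Z_\pm\cap U$, consider a vertex $(W,W')$ of positive weight. Either $W'$ is not gap-pure, or the pattern contains a pair of sign $\mp$. Put
$$\epsilon_\pm=\mp h_Y(W')\quad\text{in the first case},\qquad \epsilon_\pm=h_X(W')\quad\text{in the second}.$$
The samples $W'$ in a simplex are minors of the largest one. If that is gap-pure, they share the sign $h_X$. If not, they are all chord-pure and share $h_Y$, and the two definitions agree by Proposition \ref{pattern}. So $\epsilon_\pm$ does not depend on the vertex.

Extend it by $\epsilon_\pm=o$ on $\LL_X$ and $\epsilon_\pm=\mp o$ on $\LL_Y$. By Lemma \ref{near} and Proposition \ref{pattern}, it is locally constant on $Z_\pm$.

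The Euler class of $E_\pm^{\otimes2}$ therefore splits as $e_\pm'+e_\pm''$, with the terms localized where $\epsilon_\pm=1$ and $\epsilon_\pm=-1$. Reversal of lines, $\iota:\G\to\G$, conjugates the bundles and the sections, and changes the sign of $\epsilon_\pm$. Thus $\iota^*e_\pm'=-e_\pm''$. But $\iota$ is antipodal on both factors of $\G$, so it acts on $H^2$ as $-1$. Hence $e_\pm'=e_\pm''=e(E_\pm)$.

On $Z_+\cap Z_-$ we have $\epsilon_+=-\epsilon_-$ except on $\LL_X$. So the indices around the two copies are $e_+'e_-'$ and $e_+''e_-''$, and both equal $4$.
\end{proof}

\section{The Counting Formula}
\begin{theorem}\label{main}
Let $M$ be a generic hyperbolic surface bounding $X$. Then the number $c$ of components of $\LL_X^\circ$ and the number $z$ of alternating lines in $X$ are finite, and $c=1+z/2$.
\end{theorem}
\begin{proof}
We compute the index in Proposition \ref{index} by comparing $s$ with the square of an outward vector field. For $\bv=(\bv_+,\bv_-)$ write $\bv^2=(\bv_+^2,\bv_-^2)$.

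\smallskip
{\em Contacts.} A line in $X$ has at most four contact covectors, and they are independent. Suppose that they do not lie in a square. By Lemma \ref{small} and the proof of Lemma \ref{branch}, there are four of them. Up to reversing $\theta$, changing the signs of two makes all pairs positive. If these two were consecutive, moving the corner past them in the $t$-direction would put the original points in a square. So the covectors are
\begin{equation}\label{alt}
\fp_j=(t_j,\theta_j+j\pi),\qquad j=1,\dots,4,
\end{equation}
with the $t_j$ and the $\theta_j$ increasing over intervals of length less than $\pi$. This says exactly that the line is alternating.

Conversely, the points \eqref{alt} lie in no square, since the cyclic sequence $\sin(t_j-t)\sin(\theta_j-\theta)$ changes sign at most twice. Thus alternating lines form a closed set. They are isolated by genericity, so $z$ is finite.

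We may define angles, and identify vectors with covectors, using any continuous family of inner products on $\ell$ and $\ell^*$; this does not alter the index. At an alternating line, choose them so that $\theta_j=t_j$ for $j\le3$, and so that the arc from $t_3$ to $t_1+\pi$ is shorter than $\pi/2$. Then $\theta_4\ne t_4$ by genericity. After a slight further change, the numbers $\alpha_j=\theta_j-t_j$ alternate in sign, and $|\alpha_j|<\pi/2$. One of the vectors $\pm(\ri,0)$ is then positive on all four $\fp_j$.

Choose a vector field $\bn$ near $\partial\LL_X$ which is positive on all contact covectors, and equals this vector near each alternating line. Then $\LL_X$ is a compact Lipschitz domain out of which $\bn$ points. Its components are finite in number, and contractible by Theorem \ref{contractible}. Let $\B$ be a cross-section of the flow of $\bn$ just outside $\LL_X$. By the Poincar\'e--Hopf theorem, $\bn$ has index $c$ on $\B$, so $\bn^2$ has index $4c$.

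Let $\ell\in\B$ be close to $\ell_0\in\partial\LL_X$. A plane $\xi\in\ell^*$ of color $X$ is close to the tangent plane at a contact $x_j$ of $\ell_0$. Since $\ell_0$ lies in the bigon, $\sigma(\cdot,\xi)$ changes sign along $\ell$ only near $\pm x_j$, in the direction given by \eqref{kappa}. For one of the two orientations, which we now fix, the box of $\xi$ in a full sample therefore contains points close to $x_j\otimes\nu_j$. The same holds in every minor. We take the marked points to be such points, so that $\bn$ is positive on all of them. Away from the alternating lines, all patterns are small.

Near an alternating line, let $g_j(\ell)$ be the maximum along $\ell$, near $x_j$, of the signed distance from $X$. The $g_j$ are smooth coordinates, in which $\LL_X$ is $\{g_j\le0\}$. We may assume that $\B$ contains the tetrahedron
$$\Delta=\Big\{g_j\ge0,\ \sum g_j^2=\delta^2\Big\}$$
for a small $\delta$. Nearby lines of $\B$ outside the interior of $\Delta$ have at most three gaps, so their patterns are small. Let $\B'$ be $\B$ with the interiors of the $z$ tetrahedra deleted.

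On $\Delta$ we use the following samples $W_J$, for nonempty $J\subset\{1,2,3,4\}$. Take fixed points just to either side of every $x_j$, fixed planes just to either side of every $\nu_j$, and also $x_j,\nu_j$ for $j\in J$. The $j$th gap has width of order $\sqrt{g_j}$, and moves by only $O(\delta)$ on $\Delta$. The same is true on $\ell^*$. So $W_J$ is faithful where $g_j>\delta/10$ for all $j\in J$. A partition of unity gives a selection on $\Delta$ using only these samples, and we extend it to $U$. On $\Delta$ the marked points can be taken to be $\fp_j$ with $g_j>0$.

\smallskip
{\em Comparison on $\B'$.} Here $s=\br^2$, where $\br=(w_+e^{\ri m_+},w_-e^{\ri m_-})$. Since small patterns lie in half-spaces, after truncating $f$ we can find a continuous field $\ba$ which is positive on the following set: in each box of the largest pattern, take the convex hull of the marked points in the coordinates $(t,\theta)$. On each $\partial\Delta$ we take $\ba=\bn$. The fields $\ba$ and $\bn$ are never opposite, as both are positive on the marked points. We claim that $\ba$ and $\br$ are never opposite.

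Suppose that they are, and say $|\ba_+|\ge|\ba_-|$. Then $w_+\ne0$. The largest pattern of type $+$ has connected graph $\Gamma^+$. So $m_+$ is a value of $\theta-t$ on one of the convex hulls, or lies between its values at a positive pair of marked points. Hence $\br_+$ has the direction of $\bv_+$, where $\bv$ is a point of a hull or a positive combination $\lambda\fp+\lambda'\fp'$ of a positive pair. In the first case $|\bv_+|=|\bv_-|$, and in the second
$$|\bv_+|^2-|\bv_-|^2=4\lambda\lambda'\sin(t'-t)\sin(\theta'-\theta)>0.$$
Therefore $\langle\ba,\bv\rangle\le-|\ba_+||\bv_+|+|\ba_-||\bv_-|\le0$, contrary to the choice of $\ba$.

Thus $s$ is homotopic to $\bn^2$ on $\B'$. On $\partial\Delta$ the homotopy is the square of the linear one from $\br$ to $\bn$.

\smallskip
{\em The contribution of $\Delta$.} Let $\bv=\sum g_j\,dg_j$, with the differentials taken at the alternating line, where they are positive multiples of the $\fp_j$. Then $\langle\bv,\bn\rangle>0$, and $\bv/|\bv|$ embeds $\Delta$ in $S^3$ preserving orientation.

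We claim that on $\partial\Delta$ the fields $\br$ and $\bv$ are homotopic in the complement of $\R\bn$. Let the $\alpha_j$ tend to zero. The argument of $\br_+$ is, modulo $\pi$, a mean of the $\alpha_j$, so $\br$ avoids $\R\bn$. Modulo $\bn$, the tensor $\fp_j$ is a binary quadratic form with roots $t_j,\theta_j$. For $j\le3$ it is as close to a square as we please. A form with distinct roots lies in the span of two squares only if its roots are harmonic with respect to theirs, whereas $t_4,\theta_4$ lie in the same arc. So any three $\fp_j$ stay independent modulo $\bn$, and $\bv$ also avoids $\R\bn$.

When all $\alpha_j$ vanish, $\br$ and $\bv$ lie in $\bn^\perp$. Any three $\fp_j$ are independent, so we may choose $\ba$ in $\bn^\perp$, positive on the $\fp_j$ that occur in $\br$ and on $\bv$. The preceding argument then joins $\br$ to $\bv$ within $\bn^\perp\setminus0$. This proves the claim.

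The complement of the ray $\R_{\le0}\bn$ is contractible. So the contribution of $\Delta$ to the index of $s$ minus that of $\bn^2$ can be computed using this homotopy from $\br$ to $\bv$. It is the number of points of $\Delta$ where $s$ has the direction $\bn^2=(-1,0)$, minus the corresponding number for $\bv^2$, counted with multiplicity.

The section $s$ never has this direction, since $\arg s_+$ is twice a mean of the $\alpha_j$. When the $\alpha_j$ vanish, the $\fp_j$ are four points of a conic taken with alternating signs, so they satisfy a positive linear relation. By the independence just proved, such a relation persists modulo $\bn$. Hence $\bv$ has the direction $\bn$ at exactly one point of $\Delta$, with local degree $1$. Squaring has local degree $2$ at $\bn$. The contribution of $\Delta$ is therefore $-2$.

The index of $s$ is thus $4c-2z$. By Proposition \ref{index}, this equals $4$.
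\end{proof}

\begin{cor}
Every hyperbolic surface has a line in each component of its complement.
\end{cor}
\begin{proof}
Push $M$ slightly into $X$ and perturb it to be generic. By Theorem \ref{main}, the smaller domain contains a line. The same applies to $Y$.
\end{proof}

\section*{Conclusion}
For a generic hyperbolic surface, Theorems \ref{contractible} and \ref{main} show that the space of lines missing it is homotopy equivalent to a set of $2+z/2$ points, where $z$ now counts the alternating lines on both sides. Proposition \ref{many} shows that this set can be arbitrarily large. Arnold also asked whether every hyperbolic surface can be deformed to a quadric through hyperbolic surfaces. Our proof uses no such deformation, and we do not settle that question.

\end{document}
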